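\documentclass[12pt,twoside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\reg}{reg}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Claim}[equation]{Claim}
\newtheorem{Conjecture}[equation]{Conjecture}
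\numberwithin{equation}{section}

\title[Quasi-projectivity of Calabi-Yau manifolds]{Complete Calabi-Yau manifolds with Euclidean volume growth are quasi-projective}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete Ricci flat K\"ahler manifold with Euclidean volume growth is biholomorphic to a quasi-projective variety. This confirms Yau's compactification conjecture for such manifolds. More precisely, the ring of holomorphic functions of polynomial growth is finitely generated and the manifold is a projective crepant resolution of its spectrum. Nothing is assumed about the curvature decay, the tangent cones at infinity, the topology or the K\"ahler class.

The main tool is a global $L^2$-estimate for the $\db$-operator. Its weights are built from the heat kernel and need not be plurisubharmonic, even outside a compact set.
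\end{abstract}

\maketitle

\section{Introduction}

\subsection{Opening}
Most known complete Ricci flat K\"ahler metrics live on the complement of a divisor in a compact complex manifold. Yau \cite{Yau} conjectured that this is always the case. Some hypothesis is needed, since Anderson, Kronheimer and LeBrun \cite{AKL} found examples of infinite topological type. The volume of these examples grows more slowly than that of Euclidean space.

A complete manifold of complex dimension $m$ has \emph{Euclidean volume growth} if $|B(x_0,r)| \geq c r^{2m}$ for some $c>0$ and all $r>0$. Ricci flat K\"ahler manifolds with this property are the bubbles of non-collapsed sequences of K\"ahler-Einstein metrics. For them the conjecture takes the following form, see Sun and Zhang \cite{SZ}.

\begin{Conjecture} \label{Conj}
A complete Ricci flat K\"ahler manifold with Euclidean volume growth is biholomorphic to a quasi-projective variety.
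\end{Conjecture}

In this paper we prove Conjecture~\ref{Conj} in all dimensions. The algebraic structure is canonical: its regular functions are the holomorphic functions of polynomial growth.

\subsection{Historical context}
In complex dimension $2$ the manifolds in question are ALE and the conjecture is known \cite{BKN, Kro, CN}. In higher dimensions it has been approached under one of two additional hypotheses.

The first is that the curvature decays quadratically, so that the tangent cones at infinity have smooth links. Under this hypothesis Liu \cite{Liu} showed that the manifold is a crepant resolution of an affine variety. Conlon and Hein \cite{CH} classified the asymptotically conical metrics and Sun and Zhang \cite{SZ} showed that quadratic decay implies polynomial convergence to the cone. However, many examples have tangent cones with singular links \cite{Joy, YLi, CR, Sze}.

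The second hypothesis is that the K\"ahler form is exact. This case was studied by Donaldson and Sun \cite{DS}. It allows singular links, but it excludes compact curves and hence all non-trivial resolutions.

Without either hypothesis, Liu and Sz\'ekelyhidi \cite{LS} proved that the \emph{tangent cones} are normal affine varieties. We will rely on this theorem. For another recent result on K\"ahler manifolds without a polarization see Jiang and Liu \cite{JL}. To our knowledge, it was not known in general whether the manifold itself carries a single non-constant holomorphic function.

\subsection{Key difficulties and proof strategy}
Holomorphic functions are usually produced by H\"ormander's estimate, which requires a plurisubharmonic weight with some strict positivity. The product of the Eguchi-Hanson space with $\IC$ contains compact curves arbitrarily far out, so there no weight is strictly plurisubharmonic near infinity. Passing to a bounded domain does not help, since we know no pseudoconvex exhaustion a priori.

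Our way around this comes from Bamler's structure theory of Ricci flows \cite{Bam}, which has to do without cutoff functions and pointwise bounds. There all estimates are global and are localized only by heat kernel measures $(4\pi t)^{-n/2} e^{-f} dg$. The potential $f$ satisfies the soliton equation only in an integral sense. Geometric conclusions are drawn last, on the regular part of a limit. On a Ricci flat manifold with Euclidean volume growth the integral soliton equation reads
\[ \int_T^\infty t \int_M \Big| \nabla^2 f - \frac1{2t} g \Big|^2 (4\pi t)^{-n/2} e^{-f} dg \, dt \xrightarrow[T \to \infty]{} 0, \]
by Ni's entropy formula \cite{Ni}. So at large scales $f$ is strictly convex in an integral sense, although it cannot be so pointwise.

We show that integral control of this kind suffices for H\"ormander's method. The Hessian of the weight enters the Bochner formula paired with a $(0,1)$-form. Where the form is bounded, an $L^2$-bound on the Hessian is enough to pass to the tangent cone. Where the form is large, we integrate by parts and the Hessian disappears. We apply this to a superposition of heat kernels that decays polynomially. The resulting estimate holds on the entire manifold, so no boundary is involved.

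\section{Main results}

Let $(M,g,J)$ be a complete, connected, Ricci flat K\"ahler manifold of complex dimension $m$ with Euclidean volume growth. Fix $x_0 \in M$ and write $d := d(x_0,\cdot)$. Denote by $\OO_\delta$ the space of holomorphic functions with $|u| \leq C(u) (1+d)^\delta$ and set $\OO_P := \bigcup_\delta \OO_\delta$.

\begin{Theorem} \label{Thm_main}
The following is true:
\begin{enumerate}[label=(\alph*)]
\item $\OO_P$ is finitely generated and $W := \Spec \OO_P$ is a normal affine variety of dimension $m$.
\item The evaluation map $\pi : M \to W$ is proper, bimeromorphic and crepant.
\item There is a smooth quasi-projective variety $X$, projective over $W$, such that $M$ and $X$ are biholomorphic over $W$.
\end{enumerate}
\end{Theorem}

We record an immediate consequence.

\begin{Corollary}
$M$ is holomorphically convex and diffeomorphic to the interior of a compact manifold with boundary. If $M$ contains no compact complex curve, then it is an affine variety.
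\end{Corollary}

The analytic result behind Theorem~\ref{Thm_main} is the following.

\begin{Theorem} \label{Thm_dbar}
There is a countable set $\Sigma \subset \IR$ such that the following holds for all $\delta \in (0,\infty) \setminus \Sigma$. For every $\db$-closed $(0,1)$-form $\alpha$ for which the right-hand side below is finite, there is a function $u$ with $\db u = \alpha$ and
\[ \int_M |u|^2 (1+d)^{-2m-2\delta} dg \leq C(M,x_0,\delta) \int_M |\alpha|^2 (1+d)^{2-2m-2\delta} dg. \]
\end{Theorem}

We do not address the uniqueness of the tangent cone at infinity, nor manifolds of slower volume growth.

\section{Outline of the proof and structure of the paper}

Section~\ref{sec_prelim} collects known facts. In Section~\ref{sec_Bochner} we pass the weighted Bochner formula to a tangent cone. In Section~\ref{sec_global} we deduce the global estimate for every $\delta$ that is not the degree of a holomorphic function on some tangent cone. Arguing by blow-down away from indicial roots is familiar from the weighted theory of the Laplacian, see for example \cite{Sze}.

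In Section~\ref{sec_spectrum} we show that only countably many degrees occur. This rigidity goes back to the volume minimization of Martelli, Sparks and Yau \cite{MSY} and was established for tangent cones in \cite{DS, LS}. We include a direct proof of the form that we need.

In Section~\ref{sec_functions} we lift holomorphic functions from the cones to $M$ and construct $\pi$, following the scheme of \cite{Mok, DS, Liu}. In Section~\ref{sec_projective} we use the K\"ahler class to identify $M$ with a log canonical model.

\section{Conventions and preliminary results} \label{sec_prelim}

\subsection{Basic conventions}
If $m = 1$, then $M = \IC$, so we assume $m \geq 2$. Set $n := 2m$ and let $v > 0$ be the asymptotic volume ratio. The letters $c, C$ denote positive constants that do not depend on the index of a sequence. We omit the volume measure from integrals.

Complex tensors are measured with the Hermitian metric $g_{j \bar k}$, normalized to equal $\delta_{jk}$ on $\IC^m$. We identify a $(0,1)$-form $\beta$ with the $(1,0)$-vector field $Z$ given by $Z^j = g^{j\bar k} \beta_{\bar k}$. For a smooth weight $\varphi$ let $\Vert \cdot \Vert_\varphi$ be the norm of $L^2(e^{-\varphi})$. The adjoint of $\db$ and the associated energy are
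\[ \db^*_\varphi \beta = - \DIV Z + Z \varphi, \qquad \EE_\varphi (\beta) := \Vert \db \beta \Vert_\varphi^2 + \Vert \db^*_\varphi \beta \Vert_\varphi^2 . \]
Since $M$ is Ricci flat, the Bochner-Kodaira-H\"ormander formula for compactly supported $\beta \in W^{1,2}$ is
\begin{equation} \label{eq_BK}
 \EE_\varphi(\beta) = \int \big( |\ov\nabla Z|^2 + \varphi_{j\bar k} Z^j \ov{Z^k} \big) e^{-\varphi},
\end{equation}
where $\ov\nabla = \nabla^{0,1}$. Integration by parts also shows that $\nabla^{1,0} Z$ and $\ov\nabla Z$ have the same unweighted $L^2$-norm. Together with the Sobolev inequality, this gives
\begin{equation} \label{eq_Sob}
 \Vert Z \Vert_{L^{2n/(n-2)}}^2 + \Vert \nabla Z \Vert_{L^2}^2 \leq C \EE_0 (\beta).
\end{equation}

We will use the Cheng-Yau gradient estimate and the mean value inequality: if $u \geq 0$ and $\triangle u \geq - C s^{-2} u$, then $u(x) \leq C s^{-n} \int_{B(x,s)} u$. See \cite{Li}. The group $\pi_1(M)$ is finite \cite{And}, so some power $K_M^{\ell}$ of the flat canonical bundle has a parallel unit section $\Omega$.

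\subsection{Heat kernel bounds}
Let $K_t$ be the heat kernel based at $x_0$. By \cite{LY, Dav} we have for every $\eps \in (0,1)$
\begin{gather}
 c(\eps) t^{-m} e^{-d^2/(4-\eps)t} \leq K_t \leq C(\eps) t^{-m} e^{-d^2/(4+\eps)t}, \label{eq_Gauss} \\
 t^{1/2} |\nabla K_t| + t |\triangle K_t| \leq C t^{-m} e^{-d^2/5t}, \qquad \triangle \log K_t \geq - \frac{m}{t}. \label{eq_LY}
\end{gather}

\subsection{Tangent cones at infinity} \label{subsec_cones}
Let $R_i \to \infty$ and $M_i := (M, R_i^{-2} g, J, x_0)$. On $M_i$ the symbols $d$ and $K_t$ refer to the rescaled metric. After passing to a subsequence, $M_i$ converges to a metric cone $\CC$ with vertex $o$ and radial function $r$. We call $M_i \to \CC$ a {\bf blow-down}. The following facts can be found in \cite{CC, CCT, CN, Ding, DS}.

\begin{enumerate}[label=(C\arabic*)]
\item The regular part $\RR \subset \CC$ is a connected, dense, open Ricci flat K\"ahler manifold, which is invariant under dilations. On $\RR$ the convergence of $g$, $J$ and the normalized section $\Omega$ is smooth. The volume measures converge and $|B(o,1)|$ is $v$ times the Euclidean value.
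\item The set $\CC \setminus \RR$ has Hausdorff dimension $\leq n-4$. So it has zero capacity: it can be removed by cutoff functions whose gradients tend to $0$ in $L^2$ on bounded sets.
\item The heat kernels converge to $v^{-1} (4\pi t)^{-m} e^{-r^2/4t}$, locally uniformly on $\CC$ and smoothly on $\RR$.
\item The mean value inequality holds on $\CC$. A harmonic function on $\RR$ that is bounded on bounded sets extends to a locally Lipschitz harmonic function on $\CC$. Such a function is a convergent sum of homogeneous ones, and different degrees are orthogonal on each sphere $\{ r = const \}$.
\end{enumerate}

On $\RR$ we have $(r^2)_{j\bar k} = g_{j \bar k}$. The $(1,0)$-part $\xi$ of $r \partial_r$ is holomorphic and satisfies $|\xi| = r$, $\xi (r^2) = r^2$ and $\DIV \xi = m$. For $\la \in \IR$ let $A_\la$ be the space of holomorphic functions on $\RR$ with $\xi h = \la h$. These are the holomorphic functions that are homogeneous of degree $\la$. Set
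\[ A := \bigoplus_\la A_\la, \qquad \Sigma(\CC) := \{ \la \; : \; A_\la \neq 0 \}, \qquad \Sigma := \bigcup_{\CC} \Sigma (\CC), \]
where the union is over all blow-downs.

The next result is \cite[Theorem~1.1]{LS}, applied to $\CC$, which is its own tangent cone at $o$.

\begin{Theorem}[Liu-Sz\'ekelyhidi] \label{Thm_LS}
There are continuous functions $h_1, \ldots, h_N$ on $\CC$, holomorphic on $\RR$ and homogeneous of positive degrees, such that $F := (h_1, \ldots, h_N)$ is a homeomorphism onto a normal affine variety $W_\CC \subset \IC^N$.
\end{Theorem}

\begin{Lemma} \label{Lem_ring}
$F|_\RR$ is a holomorphic embedding, every holomorphic function on $\RR$ extends continuously to $\CC$, and $A = \IC[W_\CC]$ is generated by $h_1, \ldots, h_N$.
\end{Lemma}

\begin{proof}
A holomorphic homeomorphism onto a normal space is biholomorphic, so $F$ identifies $\RR$ with an open subset of $(W_\CC)_{\reg}$. By (C4) the map $F$ is locally Lipschitz. So the complement of $F(\RR)$ has Hausdorff dimension $\leq 2m-4$. Holomorphic functions extend across closed sets of zero $\HH^{2m-2}$-measure \cite{Shi}, and by normality they then extend to $W_\CC$. A homogeneous holomorphic function on $W_\CC$ equals one weighted homogeneous component of a Taylor series at $0$, so it is a polynomial.
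\end{proof}

\section{The Bochner formula in the limit} \label{sec_Bochner}

\subsection{Statement of the result}
Consider a blow-down $M_i \to \CC$ and let $U = \CC$ or $U = \CC \setminus \{ o \}$. By a {\bf shell} we mean a compact set $\{ s_1 \leq r \leq s_2 \} \subset U$ or the corresponding set $\{ s_1 \leq d \leq s_2 \} \subset M_i$.

\begin{Proposition} \label{Prop_limit}
Let $\varphi_i$ be smooth functions and $\beta_i$ smooth $(0,1)$-forms on $M_i$, with vector fields $Z_i$. Assume that:
\begin{enumerate}[label=(\roman*)]
\item $|\varphi_i| + |\nabla \varphi_i| + |\triangle \varphi_i|$ is uniformly bounded on each shell.
\item $\varphi_i \to \varphi$ smoothly on $U \cap \RR$ and $\varphi_{j \bar k}$ is bounded on each shell.
\item $\beta_i$, $\db \beta_i$ and $\db^*_{\varphi_i} \beta_i$ are uniformly bounded in $L^2$ on each shell.
\end{enumerate}
Then, after passing to a subsequence, the following holds:
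\begin{enumerate}[label=(\alph*)]
\item $Z_i \to Z$ weakly in $W^{1,2}_{\loc} (U \cap \RR)$ and the $L^2$-norms over each shell converge.
\item For every Lipschitz function $\chi$ such that $\chi(r)$ has compact support in $U$,
\[ \int_\RR \big( |\ov\nabla (\chi(r) Z)|^2 + \chi^2(r) \varphi_{j\bar k} Z^j \ov{Z^k} \big) e^{-\varphi} \leq \liminf_{i \to \infty} \EE_{\varphi_i} (\chi(d) \beta_i). \]
\end{enumerate}
\end{Proposition}

Note that the complex Hessians of the functions $\varphi_i$ may be very negative near $\CC \setminus \RR$.

\subsection{Proof}

\begin{proof}[Proof of Proposition~\ref{Prop_limit}.]
Fix $\chi$ and set $Y_i := \chi(d) Z_i$. By (i) and (iii) the unweighted energy of $\chi(d) \beta_i$ is bounded. So (\ref{eq_Sob}) gives
\begin{equation} \label{eq_Y}
 \Vert Y_i \Vert_{L^{2n/(n-2)}} + \Vert \nabla Y_i \Vert_{L^2} \leq C.
\end{equation}
Hence a subsequence of $Z_i$ converges weakly in $W^{1,2}_{\loc}(U \cap \RR)$ and strongly in $L^2_{\loc}(U \cap \RR)$. By (C1), the part of a shell that lies outside a large compact subset of $\RR$ has small volume for large $i$. By (\ref{eq_Y}) it then carries little $L^2$-norm. This proves (a).

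Set $Y := \chi(r) Z$ and
\[ P_i := (\varphi_i)_{j\bar k} Y_i^j \ov{Y_i^k} e^{-\varphi_i}, \qquad P := \varphi_{j\bar k} Y^j \ov{Y^k} e^{-\varphi}. \]
The gradient term in (\ref{eq_BK}) is non-negative and lower semicontinuous. So (b) reduces to the following claim.

\begin{Claim}
$\int_{M_i} P_i \to \int_\RR P$.
\end{Claim}

\begin{proof}
Integrating the Bochner formula for $|\nabla \varphi_i|^2$ against the square of a Lipschitz cutoff function and using (i) shows that $\nabla^2 \varphi_i$ is uniformly bounded in $L^2$ on each shell.

For $T \geq 1$ let $\theta$ be the function that equals $1$ on $[0,T]$, vanishes on $[2T, \infty)$ and is linear in between. Write $\theta_i := \theta(|Y_i|)$. Then $|\theta_i P_i| \leq C T^2 |\nabla^2 \varphi_i|$, so the functions $\theta_i P_i$ are uniformly integrable. They converge in $L^1$ on compact subsets of $\RR$. Therefore
\[ \int_{M_i} \theta_i P_i \longrightarrow \int_\RR \theta(|Y|) P . \]
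In the remaining part we integrate by parts:
\[ \int_{M_i} (1-\theta_i) P_i = - \int_{M_i} (\varphi_i)_j \, \nabla_{\bar k} \Big( (1-\theta_i) Y_i^j \ov{Y_i^k} e^{-\varphi_i} \Big). \]
We have $|\nabla \theta_i| \, |Y_i|^2 \leq C |Y_i| \, |\nabla Y_i|$. So by (i) and (\ref{eq_Y})
\[ \bigg| \int_{M_i} (1-\theta_i) P_i \bigg| \leq C \int_{\{ |Y_i| > T \}} \big( |Y_i| \, |\nabla Y_i| + |Y_i|^2 \big) \leq C T^{-2/(n-2)}, \]
where $C$ is independent of $i$ and $T$. Since $P$ is integrable by (ii), the claim follows by letting first $i \to \infty$ and then $T \to \infty$.
\end{proof}

This finishes the proof of the proposition.
\end{proof}

\section{A global estimate with heat kernel weights} \label{sec_global}

\subsection{Statement of the results}
For $\delta, R > 0$ define
\[ w_R = e^{-\varphi_R} := \int_{R^2}^\infty K_t \, t^{-\delta-1} dt, \qquad \rho_R := (R^2 + d^2)^{1/2}. \]
By (\ref{eq_Gauss}), (\ref{eq_LY}) we have, with constants independent of $R$,
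\begin{equation} \label{eq_w}
 c \rho_R^{-n-2\delta} \leq w_R \leq C \rho_R^{-n-2\delta}, \qquad \rho_R |\nabla \varphi_R| + \rho_R^2 |\triangle \varphi_R| \leq C.
\end{equation}

\begin{Proposition} \label{Prop_apriori}
If $\delta \in (0,\infty) \setminus \Sigma$, then there are $R_\delta, C_\delta < \infty$ such that for all $R \geq R_\delta$ and all compactly supported smooth $(0,1)$-forms $\beta$
\[ \int_M |\beta|^2 \rho_R^{-2} w_R \leq C_\delta \, \EE_{\varphi_R} (\beta). \]
\end{Proposition}

\begin{Corollary} \label{Cor_solve}
For $\delta$ and $R$ as above, every $\db$-closed $(0,1)$-form $\alpha$ with $\rho_R \alpha \in L^2(w_R)$ is of the form $\db u$ with
\[ \int_M |u|^2 w_R \leq C_\delta \int_M |\alpha|^2 \rho_R^2 w_R. \]
\end{Corollary}

Note that both estimates are invariant under rescaling.

\subsection{Proofs}

\begin{proof}[Proof of Proposition~\ref{Prop_apriori}.]
Suppose not. Then there are $R_i \to \infty$, $\sigma_i \to 0$ and $\beta_i \neq 0$ whose energy is at most $\sigma_i^4$ times the left-hand side.

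We first select a scale. Drop the index $i$ for a moment. For $j \geq 0$ let $a_j$ and $e_j$ be the integrals of
\[ |\beta|^2 \rho_R^{-2} w_R \qquad \text{and} \qquad \big( |\db \beta|^2 + |\db^*_{\varphi_R} \beta|^2 \big) w_R \]
over $\{ j \leq \log (\rho_R / R) < j+1 \}$. So $\sum e_j \leq \sigma^4 \sum a_j$.

\begin{Claim} \label{Cl_scale}
There is a $k \geq 0$ with $a_k > 0$ such that for all $j$
\[ a_j \leq e^{\sigma |j-k|} a_k, \qquad e_j \leq C \sigma^2 e^{\sigma |j-k|} a_k. \]
\end{Claim}

\begin{proof}
Call $k$ dominant if $a_k > 0$ and the first bound holds for all $j$. Given $j$, an index $k$ that maximizes $e^{-\sigma |j-k|} a_k$ is dominant and satisfies $a_j \leq e^{-\sigma|j-k|} a_k$. Therefore $\sum a_j \leq C \sigma^{-1} \sum_{k \text{ dominant}} a_k$ and
\[ \sum_k \sum_j e^{-\sigma |j-k|} e_j \leq C \sigma^{3} \sum_j a_j \leq C \sigma^2 \sum_{k \text{ dominant}} a_k. \]
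So the second bound holds for some dominant $k$.
\end{proof}

Let $k_i$ be the index from Claim~\ref{Cl_scale} and pass to a blow-down $M_i \to \CC$ at the scales $e^{k_i} R_i$. We may assume that $e^{-k_i} \to a \in [0,1]$. Set $U := \CC$ if $a > 0$ and $U := \CC \setminus \{ o \}$ if $a = 0$. After multiplication by constants, the weights become $\int_{e^{-2k_i}}^\infty K_t t^{-\delta-1} dt$. By (C3) and (\ref{eq_Gauss}) they converge on $U$ to
\[ e^{-\varphi} = c \int_{a^2}^\infty t^{-\kappa-1} e^{-r^2/4t} dt, \qquad \kappa := m + \delta, \]
and the convergence is smooth on $U \cap \RR$. Normalize $\beta_i$ such that $a_{k_i} = 1$. By (\ref{eq_w}) and Claim~\ref{Cl_scale} we can apply Proposition~\ref{Prop_limit}. We obtain a limit $Z \not\equiv 0$ with
\begin{equation} \label{eq_divfree}
 - \DIV Z + Z \varphi = 0 \qquad \text{on} \quad U \cap \RR.
\end{equation}

Let us compute the complex Hessian of $\varphi$. Write $\varphi = \Phi (\log r^2)$ and let $Z^\perp$ be the component of $Z$ orthogonal to $\xi$. Then
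\[ \varphi_{j \bar k} Z^j \ov{Z^k} = r^{-2} \big( \Phi' |Z^\perp|^2 + \Phi'' |Z - Z^\perp|^2 \big). \]
If $a = 0$, then $\Phi' = \kappa$ and $\Phi'' = 0$. If $a > 0$, then $\Phi' > 0$, because $e^{-\varphi}$ is strictly decreasing in $r$. Moreover, the substitution $t = a^2/s$ and integration by parts give
\[ \Phi' = \kappa - \bigg( \int_0^1 s^{\kappa-1} e^{(1-s) r^2/4a^2} ds \bigg)^{-1}, \]
so $\Phi'' > 0$. In both cases $\varphi$ is plurisubharmonic.

Now apply Proposition~\ref{Prop_limit}(b) with $\chi(r) = \chi_0 ( L^{-1} \log (a^2 + r^2))$, where $\chi_0$ is a fixed cutoff function that equals $1$ near $0$. The support of $\chi$ meets at most $CL$ of the regions used above. By Claim~\ref{Cl_scale} each of them contributes at most $CL^{-2} + o(1)$ to the energy as $i \to \infty$. So the right-hand side in (b) is $\leq C/L$. Letting $L \to \infty$ yields
\[ \ov\nabla Z = 0, \qquad \varphi_{j\bar k} Z^j \ov{Z^k} = 0 \qquad \text{on} \quad U \cap \RR. \]
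If $a > 0$, then this implies $Z \equiv 0$, which is impossible. If $a = 0$, then $Z = h \xi$ for a holomorphic function $h \not\equiv 0$ on $\RR \setminus \{ o \}$, which extends over $o$ if $o \in \RR$. Equation (\ref{eq_divfree}) becomes $- \xi h - m h + \kappa h = 0$. So $h \in A_\delta$, in contradiction to $\delta \notin \Sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_solve}.]
This is the usual duality argument \cite[Chapter~VIII]{Dem}. Since $M$ is complete, Proposition~\ref{Prop_apriori} extends to all forms in the domains of both $\db$ and $\db^* := \db^*_{\varphi_R}$. Let $\beta$ be in the domain of $\db^*$ and let $\beta_1$ be its projection to $\ker \db$. Then $\db^* \beta_1 = \db^* \beta$ and
\[ |\langle \alpha, \beta \rangle| = |\langle \alpha, \beta_1 \rangle| \leq \Vert \rho_R \alpha \Vert \, \Vert \rho_R^{-1} \beta_1 \Vert \leq C_\delta^{1/2} \Vert \rho_R \alpha \Vert \, \Vert \db^* \beta \Vert . \]
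The Riesz representation theorem now gives $u$.
\end{proof}

\section{Countability of the spectrum} \label{sec_spectrum}

The goal of this section is the following result. Together with Corollary~\ref{Cor_solve} and (\ref{eq_w}), it implies Theorem~\ref{Thm_dbar}.

\begin{Proposition} \label{Prop_countable}
$\Sigma$ is countable.
\end{Proposition}

\subsection{The Bergman kernel of a tangent cone}
Fix a blow-down $M_i \to \CC$. We first recover H\"ormander's estimate on $\CC$, compare \cite{LS}.

\begin{Lemma} \label{Lem_Horm}
For $u_0 \in C^\infty_c (\RR)$ and $k > 0$ there is a holomorphic function $h$ on $\RR$ with
\[ \int_\RR |h - u_0|^2 e^{-kr^2} \leq k^{-1} \int_\RR |\db u_0|^2 e^{-kr^2}. \]
\end{Lemma}

\begin{proof}
By scaling we may assume that $k = 1$. On $M_i$ we use the weight $e^{-\varphi_i} := v \pi^m K_{1/4}$, so $\varphi_i \to r^2$. Transplant $u_0$ to $M_i$ and apply $\db$. This gives closed forms $\alpha_i$, which converge smoothly to $\alpha := \db u_0$.

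Fix $\eps > 0$. By the Lax-Milgram theorem on $\ker \db$ there is a closed form $\beta_i$ such that $u_i := \db^*_{\varphi_i} \beta_i$ satisfies
\[ \db u_i + \eps \beta_i = \alpha_i, \qquad \Vert u_i \Vert^2 + \eps \Vert \beta_i \Vert^2 = \langle \alpha_i, \beta_i \rangle. \]
The forms $\beta_i$ are smooth by elliptic regularity, and $\Vert u_i \Vert, \Vert \beta_i \Vert \leq C(\eps)$. Pass to weak limits $u$ and $\beta$. Apply Proposition~\ref{Prop_limit}(b) with cutoff functions $\chi$ that equal $1$ on $[0,L]$ and satisfy $|\chi'| \leq 1/L$, and let $L \to \infty$. Since $(r^2)_{j\bar k} = g_{j \bar k}$, we obtain
\[ \max \{ \Vert \beta \Vert^2, \Vert u \Vert^2 \} \leq \liminf_{i \to \infty} \Vert u_i \Vert^2 \leq |\langle \alpha, \beta \rangle| \leq \Vert \alpha \Vert \, \Vert \beta \Vert . \]
So $\Vert \beta \Vert, \Vert u \Vert \leq \Vert \alpha \Vert$ and $\db u = \alpha - \eps \beta$. Letting $\eps \to 0$, we find a solution of $\db u = \alpha$ with $\Vert u \Vert \leq \Vert \alpha \Vert$. Set $h := u_0 - u$.
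\end{proof}

Let $\HH$ be the Hilbert space of holomorphic functions in $L^2(\RR, e^{-r^2})$. By Lemma~\ref{Lem_ring} and (C4) each element is a sum of homogeneous harmonic functions. The lowest order term is a limit of rescalings, so it is holomorphic, and by induction so are the other terms. Hence $\HH$ has an orthonormal basis $\{ \psi_j \}$ with $\psi_j \in A_{\la_j}$. Set
\[ B := \sum_j |\psi_j|^2, \qquad b := B e^{-r^2}. \]

\begin{Lemma} \label{Lem_Bergman}
We have $b \leq C$. Moreover, $b(sx) \to \pi^{-m}$ as $s \to \infty$, locally uniformly in $x \in \RR \setminus \{ o \}$.
\end{Lemma}

\begin{proof}
The value $b(x)$ is the maximum of $|h|^2 e^{-r^2}$ at $x$ over all unit vectors $h \in \HH$. Since $\triangle (|h|^2 e^{-r^2}) \geq - 2n |h|^2 e^{-r^2}$, the mean value inequality gives $b \leq C$.

For the limit we use Tian's peak sections \cite{Tian}. By scaling, $k^m b(\sqrt{k} x)$ is the maximum of $|h|^2 e^{-kr^2}$ at $x$ subject to $\int |h|^2 e^{-kr^2} = 1$. Choose holomorphic coordinates centered at $x$ in which $r^2 = 2 \operatorname{Re} p(z) + |z|^2 + O(|z|^3)$ for a holomorphic polynomial $p$. The sub-mean value property of $|h e^{-kp}|^2$ on $\{ |z| \leq k^{-2/5} \}$ implies
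\begin{equation} \label{eq_submean}
 |h(x)|^2 e^{-kr^2(x)} \leq (1+o(1)) (k/\pi)^m \int |h|^2 e^{-kr^2}
\end{equation}
whenever $h$ is holomorphic near $x$. This gives the upper bound.

For the lower bound let $u_0 := \chi e^{kp}$, where $\chi$ is a cutoff function with small support that equals $1$ near $x$. Then $\int |u_0|^2 e^{-kr^2} = (1+o(1)) (\pi/k)^m$, while $\db u_0$ has exponentially small norm. Lemma~\ref{Lem_Horm} gives a holomorphic $h$ that is exponentially close to $u_0$ in norm. By (\ref{eq_submean}), applied to $h - u_0$, we have $|h(x)|^2 e^{-kr^2(x)} \to 1$. This gives the lower bound.
\end{proof}

\subsection{The barycenter of the degrees}
Let $\Lambda \subset \IR$ be the group generated by $\Sigma(\CC)$. It is free of finite rank by Lemma~\ref{Lem_ring}.

\begin{Lemma} \label{Lem_bary}
We have $m \in \IQ \Lambda$. For every $\IQ$-linear map $\eta : \IQ \Lambda \to \IR$ we have, as $\tau \searrow 0$,
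\[ \tau^m \sum_j e^{-\tau \la_j} \longrightarrow v, \qquad \tau^{m+1} \sum_j \eta(\la_j) e^{-\tau \la_j} \longrightarrow \eta(m) v. \]
\end{Lemma}

\begin{proof}
Order the generators such that $dh_1 \wedge \ldots \wedge dh_m \not\equiv 0$ and write
\[ (dh_1 \wedge \ldots \wedge dh_m)^{\ell} = h_0 \Omega . \]
Since $\Omega$ is parallel, its Lie derivative along a holomorphic vector field $Z$ is $\ell (\DIV Z) \Omega$. Taking $Z = \xi$ shows that $h_0$ is homogeneous and that
\[ \ell m = \ell \sum_{a=1}^m \deg h_a - \deg h_0 \in \Lambda . \]

Multiplication by $\eta(\la)$ on $A_\la$ is a derivation of $A$. By Lemma~\ref{Lem_ring} it defines a holomorphic vector field $Z$ on $\RR$, which is invariant under dilations. The same computation as before gives $\DIV Z = \eta(m)$. Set $H := Z(r^2)$.

We claim that $H$ is real and that $|H| \leq C r^2$. Since $A$ is finitely generated, $|\eta(\la_j)| \leq C \la_j$. So $ZB = \sum \eta(\la_j) |\psi_j|^2$ is real and $|Z \log B| \leq C \xi \log B$. By Lemma~\ref{Lem_Bergman} we have $k^{-1} \log B(\sqrt{k}x) \to r^2(x)$ locally uniformly on $\RR \setminus \{ o \}$. Both properties pass to this limit in the sense of distributions, which proves the claim.

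Next, $H_{\bar k} = g_{j \bar k} Z^j$, so $g^{j\bar k} H_{j \bar k} = \eta(m)$. Thus $H - \frac{\eta(m)}{m} r^2$ is harmonic, and it is locally Lipschitz by (C4). This implies $|Z| \leq Cr$. By (C2) we may therefore apply the divergence theorem to $|h|^2 e^{-sr^2} Z$ for $h \in A_\la$ and $s > 0$. We obtain
\begin{equation} \label{eq_Toeplitz}
 (\eta(\la) + \eta(m)) \int |h|^2 e^{-sr^2} = s \int H |h|^2 e^{-sr^2}.
\end{equation}
For $h = 1$ and $s = 1$ this gives $\int H e^{-r^2} = \eta(m) \pi^m v$.

Let now $t > 0$. By homogeneity $\int |\psi_j|^2 e^{-(1+t)r^2} = (1+t)^{-\la_j-m}$. Summing over $j$ and using (\ref{eq_Toeplitz}) yields
\begin{align*}
 \sum_j (1+t)^{-\la_j - m} &= \int b \, e^{-tr^2}, \\
 \sum_j (\eta(\la_j) + \eta(m)) (1+t)^{-\la_j - m} &= (1+t) \int H b \, e^{-tr^2}.
\end{align*}
Dilate by $\sqrt{t}$ and apply Lemma~\ref{Lem_Bergman} and dominated convergence. As $t \to 0$, the first right-hand side times $t^m$ tends to $v$ and the second one times $t^{m+1}$ tends to $\eta(m) v$. The lemma follows with $\tau = \log (1+t)$.
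\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_countable}.]
For each cone choose an isomorphism $\iota : \IZ^k \to \Lambda$ and extend it to a linear function on $\IR^k$. Set $D(y) := \dim A_{\iota(y)}$ for $y \in \IZ^k$ and define $\mu \in \IQ^k$ by $\iota(\mu) = m$. The series $\sum D(y) z^y$ is the Hilbert series of a finitely generated graded algebra, so it is a quotient of Laurent polynomials with integer coefficients. Hence there are only countably many triples $(k, D, \mu)$. As $\Sigma(\CC) = \iota (\supp D)$, it suffices to show that the triple determines $\iota$.

Suppose that $\iota, \iota'$ belong to the same triple. The support of $D$ is a finitely generated semigroup and both functions are $\geq c|y|$ on it. Consider the measures
\[ \nu_\tau := \tau^m \sum_y D(y) \delta_{\tau y} \]
on $\IR^k$. By Lemma~\ref{Lem_bary} the integrals $\int e^{-s \iota} d\nu_\tau$ stay bounded as $\tau \to 0$, for every $s > 0$. So a subsequence converges to a measure $\nu$, and the integrals of continuous, exponentially decaying functions converge. Again by Lemma~\ref{Lem_bary}, $v^{-1} e^{-\iota} \nu$ and $v^{-1} e^{-\iota'} \nu$ are probability measures with the same barycenter $\mu$. Therefore
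\[ \int (\iota' - \iota) (e^{-\iota} - e^{-\iota'}) \, d\nu = 0. \]
The integrand is positive wherever $\iota \neq \iota'$, so $\iota = \iota'$ on $\supp \nu$.

Since $A$ is a domain, $D(y + y') \geq D(y)$ for all $y' \in \supp D$. So the non-empty set $\supp \nu$ is invariant under translation by positive multiples of $y'$. It follows that $\iota(y') = \iota'(y')$. These vectors $y'$ span $\IR^k$, so $\iota = \iota'$.
\end{proof}

\section{Holomorphic functions of polynomial growth} \label{sec_functions}

In this section we prove Theorem~\ref{Thm_main}(a), (b).

\subsection{Existence and dimension bounds}

\begin{Proposition} \label{Prop_lift}
Let $M_i \to \CC$ be a blow-down and $h \in A_\la$. Then there are $\delta < \infty$ and $u_i \in \OO_\delta$ such that $u_i \to h$ locally uniformly on $\CC$ and smoothly on $\RR$.
\end{Proposition}

\begin{proof}
By Proposition~\ref{Prop_countable} we can choose $\delta > \la$ with $\delta \notin \Sigma$. By (C2), for every $\eps > 0$ there is a cutoff function $\chi \in C^\infty_c (\RR)$ with
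\[ \int_\RR \big( |1-\chi|^2 + (1+r^2) |\db \chi|^2 \big) |h|^2 (1+r^2)^{-m-\delta} \leq \eps. \]
Transplant $\chi h$ to $M_i$ and correct it by Corollary~\ref{Cor_solve}, with $R$ equal to the blow-down scale. For large $i$ the correction has squared norm $\leq C\eps$. A diagonal argument gives holomorphic functions $u_i$ that converge to $h$ in $L^2_{\loc}(\RR)$ and satisfy $\int_{M_i} |u_i|^2 (1+d^2)^{-m-\delta} \leq C$. By the mean value inequality, $|u_i| \leq C (1+d)^\delta$ on $M_i$. The gradient estimate and elliptic regularity now imply the asserted convergence.
\end{proof}

The next lemma adapts the usual dimension count for harmonic functions \cite{Li} to heat kernel weights.

\begin{Lemma} \label{Lem_dim}
$\dim \OO_\delta \leq C \delta^m$ for all $\delta \geq 1$, with $C$ independent of $\delta$.
\end{Lemma}

\begin{proof}
Consider $k$ linearly independent functions in $\OO_\delta$ and let $G(t) > 0$ be their Gram determinant in $L^2(K_t)$. Then $G(t) = O(t^{\delta k})$ as $t \to \infty$. So for $q := 1 + 1/\delta$ there is a sequence $t \to \infty$ along which
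\[ G(t/q) \geq q^{-(\delta+1)k} G(t) \geq 4^{-k} G(t). \]
Let $u_1, \ldots, u_k$ be a basis of their span that is orthonormal in $L^2(K_t)$. The inequality between the arithmetic and geometric means gives $\sum_a \int |u_a|^2 K_{t/q} \geq k/4$.

For holomorphic $u$ we have $\triangle (|u|^2 K_t) \geq - \frac{m}{t} |u|^2 K_t$ by (\ref{eq_LY}). Apply the mean value inequality to the unit combination of the $u_a$ that is largest at a given point. This shows that $\sum_a |u_a|^2 K_t \leq C t^{-m}$. Hence
\[ \frac{k}{4} \leq C t^{-m} \int_M \frac{K_{t/q}}{K_t}. \]
By (\ref{eq_Gauss}), with $\eps$ small depending on $\delta$, we may pass to a blow-down under the integral. By (C3) the right-hand side then tends to $C q^m \int_\CC e^{-r^2/4\delta} \leq C \delta^m$.
\end{proof}

\subsection{The map to an affine variety}

\begin{Lemma} \label{Lem_proper}
There is a holomorphic map $\Psi : M \to \IC^m$ of generic rank $m$, with components in $\OO_P$, such that $|\Psi| \geq c d - C$.
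\end{Lemma}

\begin{proof}
We first claim that there is a $j \geq 1$ with the following property. For every $x$ with $d(x) \geq j$ there is a $u \in \OO_j$ with $\sup_{B(x_0,1)} |u| \leq 1$ and $|u(x)| \geq d(x)/j$.

Otherwise there is a counterexample $x_j$ for each $j$. Blow down at the scales $R_j := d(x_j)$. After passing to a subsequence, $x_j$ converges to a point $x \neq o$. By Theorem~\ref{Thm_LS} some generator $h$ satisfies $h(x) \neq 0 = h(o)$. Let $u_j \in \OO_\delta$ be the lifts from Proposition~\ref{Prop_lift}. By the gradient estimate, $|u_j - u_j(x_0)| \leq C / R_j$ on the unit ball of the original metric. On the other hand, $|u_j(x_j) - u_j(x_0)| \geq c$. For large $j$ this contradicts the choice of $x_j$.

Let $\Phi : M \to \IC^N$ be given by a basis of $\OO_\delta$, where $\delta \geq j$. Since $\sup_{B(x_0,1)} |u|$ is a norm on this finite-dimensional space, the claim implies $|\Phi| \geq cd - C$. If $\delta$ is large, then $\Phi$ has rank $m$ somewhere, by Lemma~\ref{Lem_ring} and Proposition~\ref{Prop_lift}.

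Polynomials of degree $k$ in $\Phi$ belong to $\OO_{k\delta}$. So by Lemma~\ref{Lem_dim} the Zariski closure of $\Phi(M)$ has dimension $m$. A generic linear projection $p : \IC^N \to \IC^m$ is finite on this variety and satisfies $|y| \leq C(1+|p(y)|)$ there. Set $\Psi := p \circ \Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_main}(a), (b).]
The map $\Psi$ is proper. So it is a covering of some finite degree $e$ over the complement of a proper analytic subset of $\IC^m$. Let $u \in \OO_P$. The elementary symmetric functions of its values on the fibers extend to entire functions of polynomial growth, so they are polynomials. Thus $u$ is integral of degree $\leq e$ over $\IC[\Psi]$.

By the primitive element theorem, the fraction field of $\OO_P$ is a finite extension of $\IC(\Psi)$. The integral closure of $\IC[\Psi]$ in this field is a finite module, hence so is $\OO_P$. An element of the fraction field that is integral over $\OO_P$ is locally bounded and of polynomial growth, so it belongs to $\OO_P$. This proves (a).

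Since $\Psi$ factors through $\pi$, the map $\pi$ is proper and generically finite. Its image is a closed analytic set of dimension $m$, so it is surjective. To see that it has degree one, fix a blow-down $M_i \to \CC$ at scales $R_i$. Let $V$ be a non-empty, open, relatively compact subset of $\RR$ and let $V_i \subset M_i$ be the corresponding subsets.

\begin{Claim}
For large $i$, the fiber of $\pi$ through any point of $V_i$ consists of that point only.
\end{Claim}

\begin{proof}
Suppose that $\pi(x_i) = \pi(y_i)$ for $x_i \in V_i$, $y_i \neq x_i$ and infinitely many $i$. Then all functions in $\OO_P$ agree at $x_i$ and $y_i$. We may assume that $x_i \to x \in \RR$. Distances in this proof refer to the original metric.

If $d(y_i)/R_i$ is bounded along a subsequence, then we may assume that $y_i \to y \in \CC$. Lifting the components of $F$ shows that $F(x) = F(y)$, so $x = y$. But the lifts converge smoothly to an embedding near $x$. So they are injective on a fixed neighborhood of $x$, which is a contradiction.

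If $d(y_i) / R_i \to \infty$, then we blow down at the scales $d(y_i)$ instead. Now $x_i$ converges to the vertex and $y_i$ subconverges to a different point. The lifts of some generator separate $x_i$ from $y_i$, which is again a contradiction.
\end{proof}

So $\pi$ is bimeromorphic. As $W$ is normal, $\pi$ is an isomorphism over the complement of a subset of codimension $\geq 2$. Hence $\Omega$ descends to a trivialization of $\ell K_W$ whose pullback is $\Omega$. This shows that $\pi$ is crepant.
\end{proof}

\section{Projectivity} \label{sec_projective}

It remains to show that the analytic resolution $\pi$ is algebraic and projective. For asymptotically conical metrics this is contained in \cite{CH}.

\subsection{Preliminaries}
We write $\equiv$ if two divisors or real cohomology classes have the same degree on every compact curve. Analytic divisors may be locally finite sums. We will use the following three results.

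\begin{enumerate}[label=(A\arabic*)]
\item (Negativity lemma, \cite[Lemma~1.3]{Wang}.) Let $p$ be a proper bimeromorphic map between normal complex spaces and $E$ an $\IR$-Cartier divisor on its domain. If $p_* E \geq 0$ and $E$ has non-positive degree on all curves contracted by $p$, then $E \geq 0$.
\item (\cite[Corollaire~3.2.18]{Del}.) Let $\ov{Y}$ be a smooth projective compactification of a variety $Y$ and let $\Gamma \to Y$ be a morphism from a smooth projective variety. Then $H^2(\ov{Y},\IQ)$ and $H^2(Y,\IQ)$ have the same image in $H^2(\Gamma,\IQ)$.
\item (\cite[Theorem~1.2]{BCHM}.) Let $Y \to W$ be a projective morphism of quasi-projective varieties and $(Y,\Delta)$ a klt pair such that $K_Y + \Delta$ is big over $W$. Then $(Y, \Delta)$ has a log canonical model $X$ over $W$. So $X$ is normal and projective over $W$, and on a common resolution $q : N \to Y$, $p' : N \to X$ we have
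\[ q^* (K_Y + \Delta) = p'^* L + \Theta', \]
where $L$ is ample over $W$ and $\Theta' \geq 0$ is $p'$-exceptional.
\end{enumerate}

\begin{Lemma} \label{Lem_Hodge}
If $Y$ is a smooth quasi-projective variety and $a \in H^2(Y,\IR)$, then $a \equiv D$ for an algebraic $\IR$-divisor $D$.
\end{Lemma}

\begin{proof}
By linear algebra it suffices to show the following. If a rational combination $\gamma$ of compact curves has degree zero against all algebraic divisors, then $\gamma = 0$ in $H_2(Y,\IQ)$.

Such a $\gamma$ is numerically trivial on $\ov{Y}$. By the hard Lefschetz theorem and the Lefschetz theorem on $(1,1)$-classes, it is homologically trivial in $\ov{Y}$. Apply (A2) to the disjoint union of the normalizations of its components. It follows that $\gamma$ pairs trivially with $H^2(Y,\IQ)$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{Thm_main}(c).]
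Let $Y \to W$ be a projective algebraic resolution. Choose a complex manifold $N$ with proper modifications $p : N \to M$ and $q : N \to Y$ over $W$. Since $W$ is affine, all compact curves in $M$, $N$ and $Y$ lie in fibers over $W$.

The pullback of $\Omega$ to $N$ vanishes exactly along the $p$-exceptional divisors. It descends to a holomorphic section of $K_Y^\ell$, whose divisor we write as $\ell G$. So $G \geq 0$ and $K_Y \equiv G$. The section on $N$ vanishes along the strict transform of $G$ and along every $q$-exceptional divisor. Therefore all of these divisors are $p$-exceptional.

Let $\omega$ be the K\"ahler form of $M$ and set $a := q_* p^* [\omega] \in H^2(Y,\IR)$. The class $q^* a - p^* [\omega]$ vanishes away from the exceptional set of $q$. So
\[ q^* a = p^* [\omega] + [E] \]
for a $q$-exceptional $\IR$-divisor $E$. By Lemma~\ref{Lem_Hodge} we have $a \equiv D$ for an algebraic $\IR$-divisor $D$. As $Y$ is birational over the affine variety $W$, we may add principal divisors to arrange that $D \geq 0$.

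For small $\eps > 0$ the pair $(Y, \eps D)$ is klt. Every divisor on $Y$ is big over $W$. So (A3) provides a log canonical model $X$. After replacing $N$ by a further modification, which does not change $a$, we may assume that there is a holomorphic map $p' : N \to X$ as in (A3). Then
\begin{equation} \label{eq_two}
 p'^* L + \Theta' = q^* (K_Y + \eps D) \equiv \eps p^* [\omega] + \Theta, \qquad \Theta := q^* G + \eps E.
\end{equation}
The divisor $\Theta$ is $p$-exceptional. By (\ref{eq_two}) it has non-positive degree on all curves contracted by $q$, and $q_* \Theta = G \geq 0$. So $\Theta \geq 0$ by (A1).

Next, (\ref{eq_two}) gives
\[ \Theta' - \Theta \equiv \eps p^* [\omega] - p'^* L. \]
This divisor has non-positive degree on all curves contracted by $p$ and its pushforward under $p$ is $p_* \Theta' \geq 0$. So $\Theta' \geq \Theta$ by (A1). The same argument with $p'$ in place of $p$ shows that $\Theta \geq \Theta'$. Hence
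\[ \eps p^* [\omega] \equiv p'^* L. \]

Since $\omega$ is K\"ahler and $L$ is ample over $W$, the maps $p$ and $p'$ contract the same compact curves. By Hironaka's Chow lemma, any two points in a fiber of a proper modification of a normal space can be joined by a chain of compact curves within that fiber. So $p$ and $p'$ have the same fibers. As $M$ and $X$ are normal, it follows that $p' \circ p^{-1} : M \to X$ is a biholomorphism over $W$. In particular, $X$ is smooth. This finishes the proof.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[And]{And} M. Anderson, \emph{On the topology of complete manifolds of non-negative Ricci curvature}, Topology \textbf{29} (1990).

\bibitem[AKL]{AKL} M. Anderson, P. Kronheimer, C. LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. \textbf{125} (1989).

\bibitem[Bam]{Bam} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

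\bibitem[BKN]{BKN} S. Bando, A. Kasue, H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. \textbf{97} (1989).

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[CC]{CC} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below I--III}, J. Differential Geom. \textbf{46} (1997), \textbf{54} (2000).

\bibitem[CCT]{CCT} J. Cheeger, T. Colding, G. Tian, \emph{On the singularities of spaces with bounded Ricci curvature}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem[CN]{CN} J. Cheeger, A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem[CH]{CH} R. Conlon, H.-J. Hein, \emph{Classification of asymptotically conical Calabi-Yau manifolds}, Duke Math. J. \textbf{173} (2024).

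\bibitem[CR]{CR} R. Conlon, F. Rochon, \emph{New examples of complete Calabi-Yau metrics on $\IC^n$ for $n \geq 3$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021).

\bibitem[Dav]{Dav} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge Univ. Press, 1989.

\bibitem[Del]{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[Ding]{Ding} Y. Ding, \emph{Heat kernels and Green's functions on limit spaces}, Comm. Anal. Geom. \textbf{10} (2002).

\bibitem[DS]{DS} S. Donaldson, S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry II}, J. Differential Geom. \textbf{107} (2017).

\bibitem[JL]{JL} W. Jiang, G. Liu, \emph{An $L^1$ bound for Ricci curvature on K\"ahler manifolds}, arXiv:2610.28142.

\bibitem[Joy]{Joy} D. Joyce, \emph{Quasi-ALE metrics with holonomy $SU(m)$ and $Sp(m)$}, Ann. Global Anal. Geom. \textbf{19} (2001).

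\bibitem[Kro]{Kro} P. Kronheimer, \emph{A Torelli-type theorem for gravitational instantons}, J. Differential Geom. \textbf{29} (1989).

\bibitem[Li]{Li} P. Li, \emph{Geometric analysis}, Cambridge Univ. Press, 2012.

\bibitem[LY]{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

\bibitem[YLi]{YLi} Y. Li, \emph{A new complete Calabi-Yau metric on $\IC^3$}, Invent. Math. \textbf{217} (2019).

\bibitem[Liu]{Liu} G. Liu, \emph{Compactification of certain K\"ahler manifolds with nonnegative Ricci curvature}, Adv. Math. \textbf{382} (2021).

\bibitem[LS]{LS} G. Liu, G. Sz\'ekelyhidi, \emph{Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below II}, Comm. Pure Appl. Math. \textbf{74} (2021).

\bibitem[MSY]{MSY} D. Martelli, J. Sparks, S.-T. Yau, \emph{Sasaki-Einstein manifolds and volume minimisation}, Comm. Math. Phys. \textbf{280} (2008).

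\bibitem[Mok]{Mok} N. Mok, \emph{An embedding theorem of complete K\"ahler manifolds of positive bisectional curvature onto affine algebraic varieties}, Bull. Soc. Math. France \textbf{112} (1984).

\bibitem[Ni]{Ni} L. Ni, \emph{The entropy formula for linear heat equation}, J. Geom. Anal. \textbf{14} (2004).

\bibitem[Shi]{Shi} B. Shiffman, \emph{On the removal of singularities of analytic sets}, Michigan Math. J. \textbf{15} (1968).

\bibitem[SZ]{SZ} S. Sun, J. Zhang, \emph{No semistability at infinity for Calabi-Yau metrics asymptotic to cones}, Invent. Math. \textbf{233} (2023).

\bibitem[Sze]{Sze} G. Sz\'ekelyhidi, \emph{Degenerations of $\IC^n$ and Calabi-Yau metrics}, Duke Math. J. \textbf{168} (2019).

\bibitem[Tian]{Tian} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. \textbf{32} (1990).

\bibitem[Wang]{Wang} J. Wang, \emph{On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces}, Ann. Fac. Sci. Toulouse Math. \textbf{30} (2021).

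\bibitem[Yau]{Yau} S.-T. Yau, \emph{The role of partial differential equations in differential geometry}, Proceedings of the International Congress of Mathematicians (Helsinki, 1978).

\end{thebibliography}

\end{document}
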